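\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathrm D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\dw}{\mathfrak d}
\newcommand{\tphi}{\tilde\phi}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title[Stable magnetic vortices]{Stable solutions of the magnetic Ginzburg-Landau equations in the plane: the Jaffe-Taubes conjecture for large coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

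\begin{document}

\begin{abstract}
We determine all stable finite-energy solutions of the Ginzburg-Landau (GL) equations with magnetic field in $\R^2$ when $\e$, the inverse of the GL parameter, is smaller than an absolute constant. They are the vacuum and the radial vortices of degree $\pm1$. No symmetry is assumed, and the constant depends neither on the degree nor on the energy. This proves the stability conjecture of Jaffe and Taubes for extreme type-II superconductors. We also show that, inside a bounded sample, stable solutions with energy at most $\e^{-1/2}$ have only simple and well separated vortices. The proof uses inner variations in which the magnetic potential is allowed to relax, a local form of a recent inequality of Liu and Zhao, and the Alexandrov-Bakelman-Pucci method applied to the potential of the stress-energy tensor.
\end{abstract}

\maketitle

\section{Introduction}

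\subsection{The Ginzburg-Landau equations and their stable solutions}

Let $\Omega$ be the plane or a smooth bounded planar domain. The GL energy of an order parameter $u:\Omega\to\mathbb C$ and a magnetic potential $A:\R^2\to\R^2$ is
\[
\mathrm{GL}_\e(u,A)=\frac12\int_\Omega\Big(|\nabla_Au|^2+\frac1{2\e^2}(1-|u|^2)^2\Big)+\frac12\int_{\R^2}|h-h_{\rm ex}|^2 ,
\]
where $\nabla_A=\nabla-iA$ and $h=\curl A$. The applied field $h_{\rm ex}$ is a constant, equal to $0$ when $\Omega=\R^2$. Critical points satisfy
\begin{equation}\label{GL}
-\Delta_Au=\e^{-2}u(1-|u|^2),\qquad -\nabla^\perp h=j:=\langle iu,\nabla_Au\rangle\qquad\text{in }\Omega .
\end{equation}
They are smooth in a suitable gauge and $|u|\le1$, see \cite{JT,SS07}. By a \emph{solution} we always mean a smooth solution of \eqref{GL} with $|u|\le1$. It is \emph{stable} if
\[
Q(v,a):=\frac{d^2}{dt^2}\Big|_{t=0}\mathrm{GL}_\e(u+tv,A+ta)\ge0
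\quad\text{for all }v\in C_c^\infty(\Omega,\mathbb C),\ a\in C_c^\infty(\R^2,\R^2).
\]

What does stability alone say about vortices? In the London limit $\e\to0$, Sandier and Serfaty described the limiting vorticities of critical points \cite{SS03} and asked what stability adds \cite[Open problem 15]{SS07}. Rodiac \cite{Ro} computed the limit of the second inner variation under an assumption of convergence of energies. He found that the resulting inequality is weak: without magnetic field, every limiting vorticity satisfies it. For a bounded number of vortices and no magnetic field, Serfaty \cite{Se} showed that stability passes to the renormalized energy.

The oldest form of the question concerns $\Omega=\R^2$. For each integer $d\ne0$ there is a \emph{radial vortex} $u=f_d(r)e^{id\theta}$, $A=\alpha_d(r)\nabla\theta$, whose profile is unique \cite{Mu}. At the critical coupling $\e=\sqrt2$ all finite-energy solutions are known \cite{JT}. Jaffe and Taubes \cite[Chapter III]{JT} conjectured that in the type-II range $\e<\sqrt2$ stable finite-energy solutions exist only in degrees $0$ and $\pm1$, and are radial. Among radial solutions this is settled, after earlier work \cite{ABG} for small $\e$.

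\begin{theorem}[\cite{GS}]
For $\e<\sqrt2$ the radial vortex of degree $d\neq0$ is stable if and only if $|d|=1$.
\end{theorem}

The Morse index for $d=2$ is computed in \cite{WWY}. Without symmetry, Rivi\`ere \cite{Ri} studied the conjecture for global minimizers of given degree and small $\e$, see also \cite{PR}. For the equation without magnetic field there is a very recent classification. Let $U=f(r)e^{i\theta}$ be the radial solution of degree one of
\begin{equation}\label{GL0}
-\Delta u=u(1-|u|^2)\quad\text{in }\R^2 .
\end{equation}

\begin{theorem}[\cite{LZ}]\label{thLZ}
A stable solution of \eqref{GL0} with $|u|\to1$ at infinity is constant, or equal to $U$ or $\bar U$ up to a translation and a constant phase.
\end{theorem}

\subsection{Main results}

\begin{theorem}\label{main}
There is an absolute constant $\e_0>0$ such that, for $0<\e<\e_0$, every stable solution of \eqref{GL} in $\R^2$ with finite energy is, up to a translation and a gauge transformation, the vacuum $(1,0)$ or the radial vortex of degree $1$ or $-1$.
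\end{theorem}

Thus there are no stable solutions of degree $|d|\ge2$ and no stable arrangements of vortices and antivortices. Finiteness of the energy cannot be dropped, since $u=0$ with a large constant field is a stable solution.

Our second result is local and allows an applied field. We call a zero $a$ of $u$ a \emph{$K$-vortex} if, in some gauge, the rescaled pair $(u(a+\e\,\cdot),\e A(a+\e\,\cdot))$ is within $1/K$ of $(U,0)$ or $(\bar U,0)$ in $C^1(B(0,K))$. For large $K$ such a zero is simple and has degree $\pm1$. We put $W=(1-|u|^2)^2/(2\e^2)$.

\begin{theorem}\label{local}
There are absolute constants $\eta,r_0>0$ such that the following holds for any $r,\sigma,K>0$ and all $\e<\e_1(r,\sigma,K)$. Let $(u,A)$ be a stable solution in $\Omega\supset B(x_0,2r)$ with
\[
\int_{B(x_0,2r)}\big(|\nabla_Au|^2+W+h^2\big)\le\e^{-1/2},
\]
and let $\Gamma=1+\|h\|_{L^2(B(x_0,2r))}$. Then in $B(x_0,r)$:
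\begin{itemize}
\item[1)] every zero of $u$ is a $K$-vortex, and $1-|u|^2<\eta$ at distance at least $r_0\e$ from the zeros;
\item[2)] distinct zeros are at distance at least $\e^\sigma\Gamma^{-1/2}$, and $\sup|h|+\int W\le\e^{-\sigma}\Gamma$.
\end{itemize}
\end{theorem}

This applies to stable solutions with $\mathrm{GL}_\e\le Ch_{\rm ex}^2$ and $h_{\rm ex}\le\e^{-1/5}$. In particular it covers the regime of \cite{Ro}, with no assumption of convergence of energies.

The constant $\e_0$ comes from compactness and is not explicit, and the range $\e_0\le\e<\sqrt2$ of the conjecture remains open. Both theorems rely on a pointwise inequality from \cite{LZ}, whose sign conditions are verified there by interval arithmetic. It is stated in the Appendix.

\subsection{Method of proof}

A finite-energy solution in $\R^2$ satisfies $\int(h^2-W)=0$. For point vortices $a_i$ of degrees $d_i=\pm1$ this formally reads $\sum_{i\ne j}d_id_j|a_i-a_j|K_1(|a_i-a_j|)=0$, so both signs must occur if there are two vortices or more. But translating the positive vortices relative to the negative ones then lowers the energy. The difficulty is that nothing says a priori that a stable solution resembles a family of point vortices. Its blow-ups at scale $\e$ need not satisfy the hypothesis of Theorem \ref{thLZ}, and its field may be arbitrarily large.

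We first prove that the determinant of the stress tensor controls the potential energy which is not carried by isolated simple vortices. This combines the inequality of \cite{LZ} with the fact that two nearby vortices destabilize each other, a mechanism which appears for the renormalized energy in \cite{Se}. Theorem \ref{local} follows.

We then write the stress tensor as the cofactor matrix of a Hessian, as was done for the Allen-Cahn equation in \cite{GLW}; see also \cite{Sr} for determinants of divergence-free tensors. We touch the potential from above with paraboloids, as in the Alexandrov-Bakelman-Pucci estimate and in \cite{Sa}. Contact can only occur where the energy is small enough for Theorem \ref{local}. The resulting inequality replaces $\int(h^2-W)=0$, and the regions about which we know nothing enter it with a favourable sign. The formal argument can then be carried out in the rest of the plane.

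\subsection{Organization of the paper}
Section \ref{s2} contains pointwise estimates and the inner variations. Theorem \ref{local} is proved in Section \ref{s3}. Section \ref{s4} studies contact points, and Section \ref{s5} proves Theorem \ref{main}. Quoted results are in the Appendix.

\subsection{Notations}
We set $\kappa=1/\e$, $\Lambda=\log\kappa$, $\rho=|u|$ and $w=1-\rho^2$, so that $W=\kappa^2w^2/2$. We write $\langle z,z'\rangle=\mathrm{Re}(z\bar z')$, $x^\perp=(-x_2,x_1)$ and
\begin{gather*}
\mu=\curl j+h=-\Delta h+h,\qquad \mathfrak n=|\nabla_Au|^2-|j|^2\ge0,\\
\mathcal H=|\p_1^Au|^2-|\p_2^Au|^2-2i\langle\p_1^Au,\p_2^Au\rangle .
\end{gather*}
The modified Bessel functions are $K_0$ and $K_1$. The Green function of $1-\Delta$ is $G=K_0(|\cdot|)/2\pi$, and $\|g\|_{-1}^2=\int g\,(G*g)$. We write $B_r=B(0,r)$.

\section{Inner variations and the stress-energy tensor}\label{s2}

\subsection{Pointwise estimates}
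Every solution satisfies
\begin{equation}\label{eqw}
-\Delta w+2\kappa^2\rho^2w=2|\nabla_Au|^2 .
\end{equation}

\begin{lemma}\label{point}
For a solution in $B(x,4\e)$ we have $\int_{B(x,3\e)}|\nabla_Au|^2\le Cw(x)$. If moreover $\int_{B(x,3\e)}h^2\le\kappa^2$, then at the point $x$
\begin{gather*}
|\nabla_Au|^2+\e^2|\nabla_A\nabla_Au|^2\le C\kappa^2w,\qquad \e|\nabla w|+\e^2|\D^2w|\le Cw,\\
|\nabla\rho|^2+\mathfrak n\le CW,\qquad|\nabla_Au|^2\le|\mathcal H|+CW,\qquad|\mu|\le C\kappa^2w^{3/2}+w|h| .
\end{gather*}
The same holds for solutions of \eqref{GL0} with $|u|\le1$, with $\e=1$ and $A=0$.
\end{lemma}

\begin{proof}
Take $x=0$ and measure lengths in units of $\e$. The rescaled field $b=\e^2h$ satisfies $|\nabla b|\le\e^2|\nabla_Au|$. Since $w\ge0$ and $(2-\Delta)w\ge2|\nabla_Au|^2$, we have $\int_{B_3}(w+|\nabla_Au|^2)\le Cw(0)$. Under the second assumption $b$ is thus bounded in $H^1(B_3)$, and in the Coulomb gauge $u$ and $A$ are bounded in every $C^k(B_2)$.

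Differentiating \eqref{GL} gives a linear homogeneous elliptic system for $\nabla_Au$, because $\nabla w$ and $\nabla b$ are linear in $\nabla_Au$. Hence $\|\nabla_Au\|_{C^2(B_1)}^2\le Cw(0)$, and \eqref{eqw} gives $\|w\|_{C^2(B_{1/2})}\le Cw(0)$. The last line follows from $\nabla_Au=(\nabla\rho+ij/\rho)u/\rho$ and $\mu=2\langle i\p_1^Au,\p_2^Au\rangle+wh$.
\end{proof}

Since $|\nabla h|=|j|$, the first assertion shows that the averages of $h$ on balls of radius $\e$ are always $C\kappa$-Lipschitz. On each such ball, $h$ differs from its average by $O(1)$ in mean square.

We fix a small absolute constant $\eta$. A point is \emph{bad} if $w\ge\eta$ and \emph{good} otherwise. We fix $r_0$ such that $1-f^2<\eta/4$ on $[r_0-1,\infty)$. The \emph{core} of a $K$-vortex $a$ is $B(a,r_0\e)$. For large $K$, the bad points of $B(a,K\e)$ lie in the core. In a region where the zeros are $K$-vortices $a_i$ of degrees $d_i$,
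\begin{equation}\label{jac}
\mu=2\pi\sum_id_i\delta_{a_i}-\curl Y,\qquad Y=wj/\rho^2 .
\end{equation}
Here $\int|Y|\le C\e$ on each core, and $|Y|\le C\kappa w^{3/2}$ at good points.

\subsection{The stress-energy tensor}
The tensor
\[
T_{kl}=\langle\p_k^Au,\p_l^Au\rangle-\tfrac12\big(|\nabla_Au|^2+W-h^2\big)\delta_{kl}
\]
is symmetric and divergence-free. In a ball or in the plane we can therefore write $T=\cof\D^2\Phi$, and $\Delta\Phi=\tr T=h^2-W$. We set $T^0=T-\frac12h^2\Id$ and
\begin{equation}\label{defE}
\E=-4\det T^0=|\mathcal H|^2-W^2=-4\det T+h^4-2h^2W .
\end{equation}
We use two bounds, valid for any smooth symmetric divergence-free $T$. If $\psi$ is supported in a ball $\omega$, then
\begin{equation}\label{det1}
\Big|\int\psi\det T\Big|\le C\|\D^2\psi\|_\infty\Big(\int_\omega|T|\Big)^2 .
\end{equation}
If $\psi$ is a standard radial cutoff which varies in an annulus $\mathcal A$ of fixed shape, then
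\begin{equation}\label{det2}
\Big|\int\psi\det T\Big|\le C\int_{\mathcal A}|T|^2 .
\end{equation}
Indeed, for any constant vector $c$,
\[
2\int\psi\det T=-\int T(\nabla\Phi-c)\cdot\nabla\psi=-\int(\cof\D^2\psi)(\nabla\Phi-c)\cdot(\nabla\Phi-c),
\]
and we apply the Poincar\'e inequality in $\mathcal A$ or the Sobolev-Poincar\'e inequality in $\omega$.

\subsection{Inner variations with a relaxed magnetic potential}
For $\theta\in C_c^\infty(\Omega,\R)$ let
\[
H(\theta)=\int\theta^2\mu h-\|\theta\mu\|_{-1}^2+\int|\nabla\theta|^2\mathfrak n .
\]

\begin{proposition}\label{relax}
If $(u,A)$ is stable, then $H(\theta)\ge0$. If $\theta_1,\theta_2$ have disjoint supports and $O$ is an orthogonal matrix, then
\begin{equation}\label{pair}
2\iint\tr\big(O\,\D^2G(x-y)\big)(\theta_1\mu)(x)(\theta_2\mu)(y)\,dx\,dy\le H(\theta_1)+H(\theta_2).
\end{equation}
\end{proposition}

\begin{proof}
For a unit vector $e$, the pair $V_e=(\p_e^Au,he^\perp)$ solves the linearized equations. Denote also by $Q$ the bilinear form of $Q$. Subtracting $Q(V_e,\theta^2V_e)=0$ and $Q(V_e,(0,\theta\alpha))=0$, we find for any vector field $\alpha$
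\[
Q(\theta V_e)=\int|\nabla\theta|^2|\p_e^Au|^2+(h\p_e\theta)^2,\qquad
Q(\theta V_e,(0,\alpha))=\int h\p_e\theta\curl\alpha-Z\cdot\alpha ,
\]
where $Z=(j\cdot e)\nabla\theta+\p_eh\nabla^\perp\theta$. Also $Q(0,\alpha)\le\int|\alpha|^2+(\curl\alpha)^2$, because $\rho\le1$. Hence
\[
Q(\theta V_e+(0,\alpha))\le\int|\nabla\theta|^2\big(|\p_e^Au|^2-|\nabla h|^2\big)+|\alpha-Z|^2+(\curl\alpha+h\p_e\theta)^2 .
\]
A direct computation gives
\[
F:=\curl Z+h\p_e\theta=\p_e(\theta\mu)-(1-\Delta)(\theta\p_eh).
\]
We take $\alpha=Z+\nabla^\perp G*F$, which is allowed by density. The last two terms then integrate to
\[
\|F\|_{-1}^2=\|\p_e(\theta\mu)\|_{-1}^2+\int\theta^2\mu\,\p_e^2h+\int|\nabla\theta|^2(\p_eh)^2 .
\]
Sum over an orthonormal basis $e_1,e_2$, and use $\|\nabla g\|_{-1}^2=\|g\|_2^2-\|g\|_{-1}^2$ and $\Delta h=h-\mu$. The result is $H(\theta)$.

For \eqref{pair} we start from $\theta_1V_{e_k}+\theta_2V_{Oe_k}$. The supports being disjoint, the only new term is twice the $H^{-1}$ product of $\p_{e_k}(\theta_1\mu)$ and $\p_{Oe_k}(\theta_2\mu)$. Its sum over $k$ is minus the left-hand side of \eqref{pair}.
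\end{proof}

\section{The vortices of stable solutions}\label{s3}

\subsection{A local form of the inequality of Liu and Zhao}
Let $\mathcal D$ be the density defined in Theorem \ref{ALZ}, with $\mathcal D=0$ when $|u|\equiv1$.

\begin{lemma}\label{LZloc}
Let $u$ be a stable solution of \eqref{GL0} with $|u|\le1$. For every Lipschitz function $\psi\ge0$ with compact support,
\[
\int\psi^2\mathcal D\le\int\psi^2\E+C\int\big(\psi|\nabla\psi|+|\nabla\psi|^2\big)w .
\]
Moreover, for each $K$ there is $c(K)>0$ with the following property. If $w(x)\ge\eta/2$ and $\int_{B(x,1)}\mathcal D\le c(K)$, then $u$ is within $K^{-2}$ in $C^2(B(x,2K))$ of $e^{i\beta}U(\cdot-a)$ or of its conjugate, for some $\beta\in\R$ and $|a-x|\le r_0-1$.
\end{lemma}

\begin{proof}
We may assume $|u|<1$, and $u\not\equiv0$ by stability. We use the notation of Theorem \ref{ALZ}. For $r\ge1$ we have $w\simeq r^{-2}$, $f'\simeq r^{-3}$ and $|f''|\le Cr^{-4}$. Lemma \ref{point} then gives
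\[
|\nabla r|+|\D^2r|\le Cr,\qquad|\nabla\vartheta|+|\D^2\vartheta|\le C/r .
\]
So the radial part of $\D^2y$ is $O(r)$, its tangential part is $O(1)$, and \eqref{boundV} yields $|V|\le Cw$. This bound is clear for $r\le1$. Since also $|\xi_k|^2\le Cw$, it remains to multiply \eqref{LZpt} by $\psi^2$ and to use stability in the form
\[
0\le\int\psi^2\langle\xi_k,\mathcal L_u\xi_k\rangle+|\nabla\psi|^2|\xi_k|^2 .
\]

The second assertion follows by compactness. If $\mathcal D=0$ on a ball, then $y$ is an isometry there, and $u=U\circ y$ with the same isometry in all of $\R^2$ by analyticity.
\end{proof}

\subsection{The determinant of the stress tensor controls the potential energy}

\begin{proposition}\label{key}
There are absolute constants $K_*,c_0,\gamma>0$, and for each $K\ge K_*$ constants $C,\ell_0$, with the following property. Let $(u,A)$ be a stable solution in $\Omega$, let $\omega\subset\Omega$ be a ball, and let
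\[
\lambda\ge\ell_0\e,\qquad\lambda^2\big(1+\sup_\omega|h|\big)\le c_0 .
\]
There is a function $0\le X\le W$ such that the following holds, for supports and balls at distance at least $30\lambda$ from the complement of $\omega$.
\begin{itemize}
\item[1)] If $0\le\phi\le1$ and $|\nabla\phi|\le\lambda^{-1}(\phi+\e^2\lambda^{-2})$, then
\[
\int\phi^2X\le C\e^2\int\phi^2\E+C(\e/\lambda)^\gamma\lambda^{-2}|\omega| .
\]
\item[2)] For $p>1$ and $r\ge\lambda$,
\[
\int_{B(x,r)}W\le C_p(\kappa r)^{2-2/p}\Big(\int_{B(x,r+4\lambda)}X\Big)^{1/p}+Cr^2\lambda^{-2}.
\]
\item[3)] If $\int_{B(x,5\lambda)}X<c_0$, then $\int_{B(x,\lambda)}W\le C$, and each bad point of $B(x,\lambda)$ lies in the core of a $K$-vortex whose distance to all other zeros is at least $\lambda$.
\end{itemize}
\end{proposition}

If $\phi_0$ is a smooth cutoff at a scale $d\ge\kappa^\nu\lambda$, with $\nu>0$ fixed, then $\phi=\phi_0^m$ is admissible in 1) for $m>2/\nu$ and $\e$ small.

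\begin{proof}
We measure lengths in units of $\e$ and put $\ell_*=\lambda/\e$. Then $W=w^2/2$, $|T^0|\le Cw$, $|\E|\le CW$ and $|b|\le\ell_*^{-2}$. Constants do not depend on $K$ before Step 5.

\emph{Step 1: definition of $X$.} Let $a_i$ be the $K$-vortices, and let $J$ be the set of bad points outside their cores. Let $\ell_i\ge K$ be the minimum of $\ell_*$ and of the distance from $a_i$ to the bad points outside its own core. The balls $B(a_i,\ell_i/3)$ are disjoint.

Let $\delta_0$ be a small absolute constant, fixed in Step 3, and let $m_i(s)$ be the integral of $W$ over $B(a_i,\sqrt{\ell_i})\setminus B(a_i,s)$. Among the radii $s=2^kr_0\le\ell_i^{1/4}$, let $s_i$ be the first one with $m_i(s)\le(1+\delta_0)m_i(2s)$, or the last one if there is none. If $s_i>r_0$, then $m_i(r_0)\le(1+\delta_0^{-1})(m_i(r_0)-m_i(2r_0))\le C$, and $m_i$ decays geometrically up to $s_i$. So in all cases, for some $\gamma\in(0,1/2)$,
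\begin{equation}\label{hole}
\int_{B(a_i,2s_i)}W\le C,\qquad e_i:=m_i(s_i)-m_i(2s_i)\le\delta_0m_i(2s_i)+C\ell_i^{-\gamma}.
\end{equation}
We define $X=0$ on the balls $B(a_i,2s_i)$ and $X=W$ elsewhere. Since $|\nabla w|\le Cw$, we have $\int_{B(z,1)}X\ge c_0$ for $z\in J$, if $c_0$ is small.

\emph{Step 2: counting vortices.} We claim that
\begin{equation}\label{count}
\ell_i<\ell_*\quad\Longrightarrow\quad\int_{B(a_i,3\ell_i)}X\ge c_0 .
\end{equation}
Suppose this fails for $i$. A bad point at distance $\ell_i$ from $a_i$ cannot belong to $J$, so it lies in the core of some $a_j$. If $\ell_j<\ell_i/4$, then $B(a_j,3\ell_j)\subset B(a_i,3\ell_i)$ and \eqref{count} fails for $j$. After finitely many such replacements we may assume $\ell_j\ge\ell_i/4$.

We return for a moment to the original variables, with $s=\e\ell_i$. Let $\theta_1,\theta_2$ be cutoffs centred at $a_i,a_j$, equal to $1$ up to the radius $s/40$ and to $0$ beyond $s/20$. On their supports $\int W\le C$, so H\"older's inequality gives $\int|Y|\le Cs\ell_i^{-1/2}$. Apply \eqref{jac} in each variable. For a suitable reflection $O$, the left-hand side of \eqref{pair} is then at least $(c-CK^{-1/2})s^{-2}$.

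On the other hand $\int|\nabla\theta_k|^2\mathfrak n\le Cc_0s^{-2}$, since $W=X$ where $\theta_k$ varies. Using \eqref{jac} again, with $|Y||\nabla h|\le CW$, we get
\[
\int\theta_k^2\mu h\le C(1+\sup|h|)\le Cc_0s^{-2}.
\]
This contradicts \eqref{pair} if $c_0$ is small and $K_*$ is large, and \eqref{count} is proved.

Assertion 3) follows from \eqref{count} and Step 1. For 2), consider the vortices with $\ell\le\ell_i<2\ell$ and $\ell_i<\ell_*$. The balls $B(a_i,3\ell_i)$ have bounded overlap, so the number of these vortices is at most $C\min(\int X,(\kappa r)^2\ell^{-2})$. We sum over dyadic $\ell$, add the $O(r^2\lambda^{-2})$ vortices with $\ell_i=\ell_*$, and use \eqref{hole}.

We turn to 1). The function $\tphi=\phi+\ell_*^{-2}$ varies by a bounded factor on balls of radius $10\ell_*$. Put $\X=\int\tphi^2X$ and $\N=\ell_*^{-2-\gamma}|\omega|$, so that $\X\le2\int\phi^2X+C\N$. All sums below run over points within $\ell_*$ of the support of $\phi$. By \eqref{count}, for $K'\le\ell_*$,
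\begin{equation}\label{sums}
\sum_{\ell_i<K'}\tphi(a_i)^2\le C\X\log K',\qquad
\sum_{\ell_i\ge K'}\ell_i^{-\gamma}\tphi(a_i)^2\le C(K')^{-\gamma}\X+C\N .
\end{equation}

\emph{Step 3: removing isolated vortices.} Let $K'\ge K$. Let $0\le\psi\le\phi$ vanish on $J$ and on the balls $B(a_i,2s_i)$ with $\ell_i<K'$. For the other indices assume $|\nabla\psi|\le C\tphi/\ell_i$ on $B(a_i,\sqrt{\ell_i})$. We claim that
\begin{equation}\label{exc}
\int\psi^2\E\ge\frac12\int\psi^2X-4\int|\nabla\psi|^2X-C(K')^{-\gamma}\X-C\N .
\end{equation}
First let $\psi_0$ vanish at all bad points. Multiply \eqref{eqw} by $\psi_0^2w$ and use $|\nabla_Au|^2\le|\mathcal H|+Cw^2$. For $\eta$ small this gives
\[
\int\psi_0^2\E\ge\int\psi_0^2W-2\int|\nabla\psi_0|^2W .
\]
We apply this to $\psi_0=\psi\chi$, where $\chi=0$ on the balls $B(a_i,s_i)$, $\chi=1$ outside the balls $B(a_i,2s_i)$, and $|\nabla\chi|\le C/s_i$ in between.

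It remains to estimate $\int\psi^2(1-\chi^2)\E$ on each $B(a_i,2s_i)$. There $T^0$ differs from the divergence-free tensor $T-\frac12\kappa^2b(a_i)^2\Id$ by at most $Cs_i\sup|b|\le C\ell_i^{-7/4}$. By \eqref{det2},
\[
\Big|\int_{B(a_i,2s_i)}(1-\chi^2)\E\Big|\le Ce_i+C\ell_i^{-1}.
\]
On $B(a_i,\sqrt{\ell_i})$ the oscillation of $\psi^2$ is at most $C\tphi(a_i)^2\ell_i^{-1/2}$. By \eqref{hole}, the total loss due to $a_i$, including the terms with $\nabla\chi$ and $\nabla\psi$ on $B(a_i,2s_i)$, is thus at most
\[
C_1\psi(a_i)^2e_i+C\tphi(a_i)^2\ell_i^{-1/2}
\le\int_{B(a_i,\sqrt{\ell_i})}\big(C_1\delta_0\psi^2+C\ell_i^{-1/2}\tphi^2\big)X+C\tphi(a_i)^2\ell_i^{-\gamma},
\]
where $C_1$ does not depend on $\delta_0$. We fix $\delta_0=1/(2C_1)$, and \eqref{exc} follows from \eqref{sums}.

\emph{Step 4: a bound for $\X$ in terms of $J$.} Let $J'$ be a maximal $1$-separated subset of $J$ and $\mathcal J=\sum_{z\in J'}\tphi(z)^2$, so that $\mathcal J\le C\X$. Use \eqref{exc} with $K'=K$ and $\psi=\phi\min(1,\dist(\cdot,J))$. If $K_*$ is large, we obtain
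\begin{equation}\label{first}
\tfrac18\X\le\int\phi^2\E+C\mathcal J+C\N .
\end{equation}

\emph{Step 5: a bound for $\mathcal J$.} Take large parameters $K'$, $L$ and $L'\ge LK'$. Let $Z$ be the union of $J'$ and $\{a_i:\ell_i<K'\}$, and let
\[
\Theta=\frac\pi2\min\Big(1,\frac{\log_+(\dist(\cdot,Z)/K')}{\log L}\Big).
\]
By \eqref{sums}, $\sum_Z\tphi^2\le C\X\log K'$. Hence $\int\tphi^2|\nabla\Theta|^2\le C\X\log K'/\log L$. If $\ell_i\ge K'$, then $\dist(a_i,Z)\ge\ell_i$. So \eqref{exc} applies to $\phi\sin\Theta$ and gives
\begin{equation}\label{sin}
\int\phi^2\sin^2\Theta\ \E\ge-C(K')^{-\gamma}\X-C\N .
\end{equation}
Applying the Cauchy-Schwarz inequality on each $B(a_i,2s_i)$ and on the complement of these balls, we also get
\begin{equation}\label{cap}
\int\tphi^2|\nabla\Theta|w\le C\Big(\frac{\log K'}{\log L}\Big)^{1/2}\X+C(K')^{-\gamma}\X+C\N .
\end{equation}

Now take a partition $\sum\zeta_k^2=1$ subordinate to balls of radius $L'$ with bounded overlap, with $|\nabla\zeta_k|\le C/L'$. By Lemma \ref{point} and compactness, on twice each ball and in a suitable gauge, $(u,A)$ is within $o(1)$ in $C^2$ of a pair $(u_k,0)$, where $u_k$ is a stable solution of \eqref{GL0}. Here $o(1)\to0$ uniformly as $\ell_*\to\infty$. By the definition of $J$ and Lemma \ref{LZloc}, the density $\mathcal D$ of $u_k$ has integral at least $c(K)$ on $B(z,1)$ for every $z\in J'$ in the $k$-th ball.

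Apply Lemma \ref{LZloc} to $u_k$ and $\zeta_k\phi\cos\Theta$, and sum over $k$. The function $\cos\Theta$ equals $1$ near $J$ and is supported within $LK'$ of $Z$. Therefore, with a new constant $c(K)>0$,
\[
c(K)\mathcal J\le\int\phi^2\cos^2\Theta\ \E+C\int\tphi^2|\nabla\Theta|w+C(K,K',L)\Big(\frac1{L'}+o(1)\Big)\X+C(K)\N .
\]
Add \eqref{sin} and use \eqref{cap}. Given $\delta>0$, choose successively $K'$, $L$, $L'$ and $\ell_0$ so that
\[
c(K)\mathcal J\le\int\phi^2\E+\delta\X+C(K)\N .
\]
For $\delta$ small, this and \eqref{first} prove 1).
\end{proof}

\subsection{Proof of Theorem \ref{local}}
We may assume that $K\ge K_*$ and that $\sigma$ is small. Lemma \ref{point} gives $|\nabla h|\le C\kappa$. Interpolating with $\int|\nabla h|^2\le\kappa^{1/2}$ and using Morrey's inequality, we get $|h|\le\kappa^{0.26}$ in $B(x_0,7r/4)$. For $x\in B(x_0,3r/2)$ put
\[
\varrho=\kappa^{-\sigma},\qquad\beta=\sup_{B(x,2\varrho)}|h|,\qquad\lambda=\min\big(c_0^{1/2}(1+\beta)^{-1/2},\varrho^2\big)\ge c\kappa^{-0.13}.
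\]
Apply Proposition \ref{key} on balls of radius $R=\kappa^\nu\lambda$ centred in $B(x,\varrho)$, with $\nu=\min(\sigma/2,\gamma/4)$. By \eqref{defE} and \eqref{det1}, the right-hand side of 1) is at most
\[
C\e^2(R^{-2}\kappa+\beta^4)+C(\e/\lambda)^\gamma\kappa^{2\nu}=o(1).
\]
So 3) applies. This proves the first assertion of the theorem. It also shows that in $B(x,\varrho)$ the zeros are $\lambda$-separated, and that their number and $\int W$ are at most $C\varrho^2\lambda^{-2}$.

Truncate the fundamental solution of $-\Delta$ at scale $\varrho$ and mollify it at scale $\e$. This gives
\[
h(x)=\int\mathcal K(\mu-h)+O(\Gamma/\varrho),
\]
with $\mathcal K$ supported in $B(x,\varrho)$, $|\mathcal K|\le C\Lambda$ and $|\nabla\mathcal K(y)|\le C/(\e+|x-y|)$. We insert \eqref{jac}. Each core contributes $O(\Lambda)$, and $|Y|^2\le CW$ outside the cores. Hence
\[
|h(x)|\le C\Gamma/\varrho+C\Lambda\varrho^2(\beta+\lambda^{-2})\le\kappa^{3\sigma}\Gamma+\kappa^{-\sigma}\beta .
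\]
After $O(1/\sigma)$ iterations, $|h|\le C\kappa^{3\sigma}\Gamma$ in $B(x_0,5r/4)$. Thus $\lambda^{-2}\le C\kappa^{4\sigma}\Gamma$, and the second assertion follows since $\sigma$ is arbitrary. \qed

\section{Contact points of the stress potential}\label{s4}

From now on $(u,A)$ is a stable solution in $\R^2$ with finite energy. We fix a small absolute constant $\sigma$, take $\e$ small, and put
\[
t=\kappa^{1/3},\qquad\tau=\kappa^{-\sigma}.
\]
The subscript $\tau$ denotes convolution with a standard radial mollifier at scale $\tau$. By Theorem \ref{AJT}, $T$ decays exponentially, and we may choose $\Phi$ so that $\Phi$ and $\nabla\Phi$ do too. Let $\mathcal C$ be the set of points $x_0$ such that
\[
\Phi_\tau(x)\le\Phi_\tau(x_0)+\nabla\Phi_\tau(x_0)\cdot(x-x_0)+\tfrac t2|x-x_0|^2\qquad\text{for all }x\in\R^2 .
\]
Define $\F=\tr T_\tau-t^{-1}\det T_\tau$ on $\mathcal C$, and $\F=t$ outside $\mathcal C$.

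\begin{lemma}\label{abp}
We have $\int_{\R^2}\F\le0$.
\end{lemma}

\begin{proof}
The negative part of $\F$ is integrable, and $t\F=t^2-\mathbf 1_{\mathcal C}\det(t\Id-\D^2\Phi_\tau)$, where the determinant is nonnegative on $\mathcal C$. For $|q|\le tR$, the function $\frac t2|x|^2-\Phi_\tau-q\cdot x$ has a minimum at some $x\in\mathcal C$. There $tx-\nabla\Phi_\tau(x)=q$, so $|x|\le R'=R+O(e^{-cR})$. The area formula gives
\[
\pi t^2R^2\le\int_{\mathcal C\cap B_{R'}}\det(t\Id-\D^2\Phi_\tau),
\]
and we let $R\to\infty$.
\end{proof}

\begin{proposition}\label{contact}
If $x_0\in\mathcal C$, then $\int_{B(x_0,15)}(|\nabla_Au|^2+W+h^2)\le\kappa^{1/2}$.
\end{proposition}

\begin{proof}
Take $x_0=0$ and subtract an affine function from $\Phi$, so that $\Phi_\tau(0)=0$ and $\Phi_\tau\le t|x|^2/2$. Then $(h^2)_\tau(0)\le2t+\kappa^2/2$. By Lemma \ref{point} and the remark after it, $|h|+|\nabla h|\le C\kappa$ and $|\D^2\Phi|\le C\kappa^2$ in $B_{100}$. Let
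\[
S(r)=\kappa^{-2}\int_{B_r}\big(|\Phi|+h^2+W\big).
\]

\emph{Step 1: $S(50)\to0$ as $\e\to0$, uniformly.} Consider any sequence of such solutions with $\e\to0$. Apply Proposition \ref{key} with $K=K_*$, $\omega=B_{100}$ and $\lambda=c\kappa^{-1/2}$. Along a subsequence, $\kappa^{-2}\Phi\to\Phi_\infty\in C^{1,1}$ and $\kappa^{-1}h\to h_\infty$ uniformly. The quantities $\kappa^{-2}W$, $\kappa^{-2}X$ and $\kappa^{-2}T^0$ have weak-$*$ limits $W_\infty$, $X_\infty$ and $T^0_\infty$. We have $\Phi_\infty\le0=\Phi_\infty(0)$.

The Hessian determinant is weakly continuous, so $\kappa^{-4}\E\rightharpoonup-4\det T_\infty^0$. Assertion 1), and assertion 2) with $p=2$, give at Lebesgue points
\begin{equation}\label{ell}
W_\infty^2\le CX_\infty\le-C\det T^0_\infty .
\end{equation}
The eigenvalues $\alpha\ge\alpha'$ of $T_\infty^0$ have sum $-W_\infty$. By \eqref{ell}, $\alpha\ge0$ and $\alpha(\alpha+W_\infty)\ge cW_\infty^2$. Hence $\alpha+c_1\alpha'\ge0$ for an absolute constant $c_1>0$.

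The eigenvalues of $\D^2\Phi_\infty$ are $\alpha+h_\infty^2/2$ and $\alpha'+h_\infty^2/2$. Thus $\Phi_\infty$ is a subsolution of a uniformly elliptic equation in nondivergence form with measurable coefficients. The strong maximum principle \cite[Theorem 9.6]{GT} gives $\Phi_\infty=0$. Then $T^0_\infty=-\frac12h_\infty^2\Id$, and \eqref{ell} forces $W_\infty=0$ and $h_\infty=0$.

\emph{Step 2: iteration.} Let $20\le r<r+d\le50$ with $d\ge\Lambda^{-C}$, and put $S=S(r+d)$ and $p=1.01$. The sign $\lesssim$ allows a factor $Cd^{-C}$. Each of the following estimates holds on a ball slightly smaller than the previous one, and all these balls contain $B_{r+d/2}$.

Since $|\Delta\Phi|\le C\kappa^2$, the Calder\'on-Zygmund estimate, Lemma \ref{point} and Morrey's inequality give
\begin{equation}\label{cz}
\|\D^2\Phi\|_{L^p}+\big\||\nabla_Au|^2\big\|_{L^p}+\sup h^2\lesssim\kappa^2S^{1/p}.
\end{equation}
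By \eqref{defE} and \eqref{det1}, $\int\phi^2\E\lesssim\kappa^4S^{2/p}$ for cutoffs $\phi$ at scale $d$. We apply Proposition \ref{key} with $\lambda^{-2}=C(\sup|h|+\kappa^{1/10})$. Young's inequality gives $\kappa^{-2}\lambda^{-2}\lesssim S^{1.1/p}+\kappa^{-11/6}$. By 1) and 2),
\[
\kappa^{-2}\int W\lesssim\big(S^{1.1}+\kappa^{-11/6}\big)^{1/p^2}.
\]
For $\varrho\le r+d/4$, Green's formula reads
\[
\frac1\varrho\int_{\p B_\varrho}\Phi_\tau=\int_{B_\varrho}\big((h^2)_\tau-W_\tau\big)\log\frac\varrho{|x|}.
\]
Since $\Phi_\tau\le Ct$, we deduce that $\int_{B_{r+d/8}}(|\Phi_\tau|+(h^2)_\tau)\lesssim t+\|W\|_{L^p}$. Moreover $\Phi_\tau-\Phi$ is the convolution of $\Delta\Phi$ with a kernel of mass $O(\tau^2)$ supported in $B_\tau$. Using $W\le\kappa^2$ to estimate $\|W\|_{L^p}$, we arrive at
\[
S(r)\le Cd^{-C}\big(S(r+d)^{1.05}+t\kappa^{-2}\big).
\]
We iterate from $S(50)=o(1)$ with $d=2^{-k}$ at step $k$. The decay is doubly exponential until the second term dominates, which takes $O(\log\Lambda)$ steps. Hence $S(20)\le\Lambda^C\kappa^{-5/3}$. By \eqref{cz}, the energy in $B_{15}$ is at most $\Lambda^C\kappa^{0.36}$.
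\end{proof}

\section{Proof of the main theorem}\label{s5}

\subsection{The regions of large energy}
Divide the plane into unit squares $P$ with centres $x_P$. Call $P$ \emph{hot} if $\int_{B(x_P,10)}(|\nabla_Au|^2+W+h^2)>\kappa^{1/2}$. Call it \emph{warm} if it is hot or if $\int_Ph^2\ge M:=\kappa^{20\sigma}$. Let $n<\infty$ be the number of warm squares, and let $\dw$ be the distance to their union, with $\dw=\infty$ if $n=0$. With $L=\kappa^{2\sigma}$, put
\[
\chi=\frac{\big(e^{-\tau(L-\dw)_+}-e^{-\tau L/2}\big)_+}{1-e^{-\tau L/2}},\qquad g=\chi^2 .
\]
Then $\chi=0$ for $\dw\le L/2$, $\chi=1$ for $\dw\ge L$, and $|\nabla\chi|\le2\tau(\chi+e^{-\kappa^\sigma/2})$.

\begin{lemma}\label{warm}
We have $\int(1-g)\F\ge cMn$.
\end{lemma}

\begin{proof}
By Proposition \ref{contact}, $\F=t$ on hot squares. On any other square $P$, Theorem \ref{local} gives $\int_PW_\tau\le\kappa^\sigma\Gamma_P$ and $W_\tau\le t$, where $\Gamma_P=1+\|h\|_{L^2(B(x_P,10))}\le2\kappa^{1/4}$. On $\mathcal C$ we have $\tr T_\tau\le2t$ and $\F\ge\tr T_\tau-(\tr T_\tau)^2/(4t)$. Therefore
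\[
\F\ge\tfrac12\min\big((h^2)_\tau,t\big)-2W_\tau\qquad\text{on }P .
\]
The positive terms give a gain of at least $c\max(M,\min(\int_Ph^2,\tau^2t))$ within distance $1$ of each warm square $P$, and $g=0$ there.

If $\Gamma_P\ge C\sqrt M$, some warm square $P'$ near $P$ has $\int_{P'}h^2\ge c\Gamma_P^2$. Its gain is much larger than the loss $2\kappa^\sigma\Gamma_P$. The remaining losses occur on $O(L^2n)$ squares and add up to $O(\kappa^{15\sigma}n)$.
\end{proof}

\subsection{Estimates away from the warm squares}
Until the end of Section \ref{signs} we assume that $n\ge1$ or that $u$ has at least two zeros, and we look for a contradiction.

Write $F\preceq F'$ if $F\le C\kappa^{C\sigma}F'$, with an absolute constant in the exponent. Theorem \ref{local} applies on $\{\dw\ge20\}$. There $|h|\preceq1$, and the zeros are $K_*$-vortices whose mutual distances have inverses $\preceq1$. A unit ball contains at most $C\kappa^{12\sigma}$ of them.

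Let $\delta(x)=\min(\dist(x,\{u=0\}),\dw(x)/2)$ and $\bar\delta=\min(\delta+\e,1)$. On $\{\dw\ge L/8\}$ we claim that
\begin{equation}\label{decay}
|h|\preceq e^{-0.9\delta},\qquad w\preceq(\e/\bar\delta)^{1.9}e^{-1.8\delta}.
\end{equation}
At good points $-\dive(\rho^{-2}\nabla h)+h=0$, with $\rho^2\ge1-\eta$. The first bound follows by testing this equation with $e^{-1.9|\cdot-x|}h$ times a cutoff, and by local boundedness.

On a good ball $B(x,\varrho)$ with $\e\le\varrho\le1$, Meyers' estimate bounds the $L^{40}$ average of $|\nabla h|$ on $B(x,\varrho/2)$ by $C\varrho^{-1}\sup|h|$, since $\eta$ is small. Also $-\Delta w+\kappa^2w\le4|\nabla h|^2$ there, by \eqref{eqw} and Lemma \ref{point}. Hence
\[
w(x)\le C(\e/\varrho)^{1.9}\sup_{B(x,\varrho)}h^2+Ce^{-\kappa\varrho/4}\sup_{B(x,\varrho)}w .
\]
This gives the second bound, directly for $\delta\le2$ and by iteration for $\delta>2$. With Lemma \ref{point} we deduce
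\begin{equation}\label{mu}
|\mu|+W\preceq\e^{0.85}\bar\delta^{-2.85}e^{-2.7\delta},\qquad|\nabla h|\preceq\kappa^{0.05}\bar\delta^{-0.95},\qquad|T_\tau|\preceq\kappa^{0.1}e^{-1.8\delta}.
\end{equation}

Let $a_i$ be the zeros with $\dw(a_i)\ge L/4$, and let $d_i$ be their degrees. Let $r_i$ be the minimum of $\dw(a_i)/2$ and of the distance from $a_i$ to the other zeros. Put
\begin{gather*}
r_{ij}=|a_i-a_j|,\qquad k_{ij}=r_{ij}K_1(r_{ij})\ge e^{-r_{ij}},\qquad\chi_i=\chi(a_i),\\
\Sigma_\pm=\sum_{i\ne j,\ d_id_j=\pm1}\chi_i\chi_jk_{ij},\qquad\mathcal R=n+\sum_{i\ne j}k_{ij}.
\end{gather*}
Then $\sum_ie^{-r_i}\preceq\mathcal R$ and $\mathcal R\preceq\Sigma_++\Sigma_-+n$. We call a quantity \emph{negligible} if its absolute value is $\preceq\e^{1/10}\mathcal R$. For $\sigma$ small it is then $o(\Sigma_++\Sigma_-+n)$.

Let $\omega_i=B(a_i,0.45r_i)$, $\mu_i=\mu\mathbf 1_{\omega_i}$ and $\mu_0=\mu-\sum_i\mu_i$. Let $\zeta_i$ be a radial cutoff equal to $1$ on $\omega_i$ and supported in $B(a_i,r_i/2)$. We record three facts.

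(a) By \eqref{mu} and \eqref{jac},
\[
\int|\mu_i|\preceq1,\qquad\Big|\int\mu_i-2\pi d_i\Big|+\int|x-a_i|e^{2|x-a_i|}|\mu_i|\preceq\e^{0.85}.
\]
Consequently $\iint G(x-y)\mu_i(x)\mu_j(y)=2\pi d_id_jK_0(r_{ij})(1+o(1))$ for $i\ne j$. Likewise, on every unit ball, $h_i=G*\mu_i$ equals $d_iK_0(|\cdot-a_i|)$ with a relative error $\preceq\e^{1/2}$ in $L^2$.

(b) Since $2.7\times0.45>1$, the integral of $(1+\delta)^2(|\mu|+W)$ over $\{\dw\ge L/3\}\setminus\bigcup\omega_i$, and over the annuli $B(a_i,r_i/2)\setminus\omega_i$, is $\preceq\e^{0.85}\mathcal R$.

(c) By Lemma \ref{point} and the remark after it, $\int_{B(y,1)}|\mu|\le C\kappa^2(1+\dist(y,\{\dw\ge L/8\}))$. The set $\{\dw<L/3\}$ has area $O(L^2n)$ and lies at distance at least $L/24$ from $\{\dw\ge3L/8\}$. Its interaction through $G$ with the latter set therefore carries a factor $e^{-cL}$ and is negligible.

\subsection{The trace of the stress tensor}

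\begin{lemma}\label{press}
Up to a negligible term, $\int g\F\ge\Sigma_+-4\Sigma_--C\kappa^{16\sigma}n$.
\end{lemma}

\begin{proof}
On the support of $g$ we have $|T_\tau|\le t/10$. So $\F\ge\tr T_\tau-t^{-1}\det T_\tau$ there, both on and off $\mathcal C$.

If $\dw(a_i)\ge2L$, then $g=1$ on the support of $\zeta_i$. By \eqref{det2} and \eqref{mu}, $|\int\zeta_i\det T_\tau|\preceq\kappa^{0.2}e^{-r_i}$. On the rest of the support of $g$ we use \eqref{mu} directly. Altogether $|\int g\det T_\tau|\preceq\kappa^{0.2}\mathcal R$, which is negligible after division by $t$.

Next, $\int g\tr T_\tau=\int g_\tau(h^2-W)$ and $h=\sum_ih_i+G*\mu_0$. By (b) and (c), up to a negligible term this integral is at least
\begin{equation}\label{three}
\sum_{i\ne j}\int g_\tau h_ih_j+\sum_i\int\big(h_i^2-\zeta_iW\big)-\int(1-g_\tau)\sum_ih_i^2 .
\end{equation}
The last integral is $O(\kappa^{16\sigma}n)$ by (a).

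For the first sum we use (a) and $\int K_0(|x-a_i|)K_0(|x-a_j|)\,dx=\pi k_{ij}$. If $r_{ij}\le\Lambda^2$ and $|x-a_i|\le\Lambda^2$, then $g_\tau(x)=(1+o(1))\chi_i\chi_j+O(e^{-\Lambda^2})$. The difference $g_\tau(x)-\chi_i\chi_j$ vanishes unless one of $x,a_i,a_j$ lies in $\{\dw\le L+1\}$. So the other pairs and points produce an error $\preceq e^{-\Lambda^2/4}n$. The first sum is thus $(\pi+o(1))\Sigma_+-(\pi+o(1))\Sigma_-$ plus a negligible term.

Finally, the tensor $T'=j\otimes j-\frac12(|j|^2-h^2)\Id$ satisfies $\dive T'=\mu\nabla h$, $\tr(T-T')=-W$ and $|T-T'|\le CW$. Testing $\dive T=0$ with $\zeta_i(x-a_i)$ gives
\[
\int\zeta_i\mu\,(x-a_i)\cdot\nabla h=-\int\zeta_iW+O\Big(\int_{\{\nabla\zeta_i\ne0\}}W\Big).
\]
On the other hand $\int\mu_i(x-a_i)\cdot\nabla h_i=-\int h_i^2$. By (b), the second sum in \eqref{three} therefore equals
\[
\sum_i\int\mu_i\,(x-a_i)\cdot\nabla G*(\mu-\mu_i)
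\]
up to a negligible term. By (a), each $\mu_j$ with $j\ne i$ contributes $\preceq\e^{0.85}e^{-r_{ij}}$. The part of $\mu_0$ in $\{\dw\ge L/3\}$ is negligible by (b). The other part produces a gradient $\preceq e^{-(\dw-L/3)_+/2}$ on the $\omega_i$, so its contribution is $\preceq\e^{0.85}n$ by (a).
\end{proof}

\subsection{Vortices of opposite signs}\label{signs}

\begin{lemma}\label{opp}
Up to a negligible term, $\Sigma_-\le o(1)\Sigma_+$.
\end{lemma}

\begin{proof}
Define the $\Lambda^{-1}$-Lipschitz function
\[
R(x)=\Lambda^2+\min\Big\{\min_i\Big(r_i+\frac{|x-a_i|}\Lambda\Big),\ \frac{(\dw(x)-L)_+}\Lambda\Big\}.
\]
Let $R_i=R(a_i)$ and $\phi_i=\chi_i\sqrt{R_i}=\Lambda\chi_i+\sqrt{R_i}-\Lambda$. We use Proposition \ref{relax} with $\theta=\sum_id_i\phi_i\zeta_i$. Since $h=G*\mu$, it gives
\[
\frac12\iint G(x-y)\big(\theta(x)-\theta(y)\big)^2\mu(x)\mu(y)+\int|\nabla\theta|^2\mathfrak n\ge0 .
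\]
The function $\theta$ is constant on each $\omega_i$ and supported in $\{\dw\ge3L/8\}$, and $R\preceq1+\delta$ outside the $\omega_i$. By (b) and (c), the last integral and all terms containing $\mu_0$ are negligible. By (a), up to a negligible term,
\begin{equation}\label{stab}
\sum_{d_id_j=-1}(\phi_i+\phi_j)^2K_0(r_{ij})\le2\sum_{i\ne j,\ d_id_j=1}(\phi_i-\phi_j)^2K_0(r_{ij}).
\end{equation}

We have $(\phi_i-\phi_j)^2\le2\Lambda^2(\chi_i-\chi_j)^2+2|R_i-R_j|$. Pairs with $r_{ij}>\Lambda^2$ and one point in $\{\dw\le L\}$ are negligible. For all other pairs, the bound on $\nabla\chi$ shows that this expression is at most $o(1)\chi_i\chi_jr_{ij}$, up to negligible errors. As $K_0\le K_1$, the right-hand side of \eqref{stab} is $o(1)\Sigma_+$ plus a negligible term.

If $r_{ij}\le4R_i$, then $R_j\ge R_i/2$ and $k_{ij}\le CR_iK_0(r_{ij})$. Hence $\chi_i\chi_jk_{ij}\le C\phi_i\phi_jK_0(r_{ij})$, and these terms of $\Sigma_-$ are controlled by \eqref{stab}. The sum of the remaining terms is
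\[
\preceq\sum_ie^{-3R_i}\le e^{-3\Lambda^2}\sum_i\Big(\sum_le^{-3r_l-3r_{il}/\Lambda}+e^{-3(\dw(a_i)-L)_+/\Lambda}\Big)\preceq e^{-3\Lambda^2}\mathcal R,
\]
which is negligible.
\end{proof}

Lemmas \ref{abp}, \ref{warm}, \ref{press} and \ref{opp} together give
\[
0\ge\int\F\ge c(\Sigma_++\Sigma_-)+cMn .
\]
Hence $n=0$, so that $\chi\equiv1$, and there is no pair of zeros. This is the desired contradiction.

\subsection{Solutions with at most one zero}
We now know that $n=0$ and that $u$ has at most one zero. If it has none, multiplying $-\dive(\rho^{-2}\nabla h)+h=0$ by $h$ gives $h=0$. Then $\int W=\int h^2-\int\Delta\Phi=0$, and the solution is the vacuum.

Suppose that the only zero is the origin, with degree $1$ after conjugation. By Theorem \ref{local}, all bad points lie in its core, and the rescaled solution tends to $U$ as $\e\to0$. The generator of rotations $(v,a)=(x^\perp\cdot\nabla_Au,-hx)$ solves the linearized equations and decays exponentially, and $v(0)=0$. Write $v=u(p+iq)$ with $p,q$ real and locally bounded. Then $p=\p_\theta\rho/\rho$ and $\curl a=\p_\theta h$. Using the equation for $\rho$, the identity $Q(v,a)=0$ becomes
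\[
\int\rho^2\big(|\nabla p|^2+|\nabla q-a|^2\big)+2\kappa^2\rho^4p^2+4p\,j\cdot(\nabla q-a)+(\curl a)^2=0 .
\]
Since $|j|^2\le C\kappa^2\rho^2w$, and $w\le\eta$ outside the core, we obtain
\begin{equation}\label{coer}
\int\rho^2\big(|\nabla p|^2+|\nabla q-a|^2\big)+\kappa^2\rho^4p^2+(\curl a)^2\le C\kappa^2\int_{B_{r_0\e}}p^2 .
\end{equation}

We claim that the right-hand side vanishes for small $\e$. Otherwise take a sequence $\e\to0$, rescale by $\e$, and normalize $(v,a)$ so that $\int_{B_{r_0}}p^2=1$. The rescaled $\curl a$ is $O(\e)$ in $L^2$. On any fixed ball we can add a gauge mode $(i\psi u,\nabla\psi)$ so that $a$ is divergence-free and tends to $0$ in $H^1$, and so that $q$ has mean zero on $B_2\setminus B_1$. This changes neither $p$ nor $v(0)$.

By \eqref{coer}, $v$ is bounded in $L^2_{\rm loc}$. By elliptic regularity, a subsequence converges in $C^1_{\rm loc}$ to a solution $v_\infty=U(p+iq)$ of $\mathcal L_Uv_\infty=0$, with
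\[
v_\infty(0)=0,\qquad\int_{B_{r_0}}p^2=1,\qquad\int f^2(|\nabla p|^2+|\nabla q|^2)+f^4p^2<\infty .
\]
The second property survives because $|p|\le|v|/\rho$ stays bounded near the origin.

The equation for $q$ is $\dive(f^2\nabla q+2pf^2\nabla\theta)=0$. So the mean of $q$ on circles is constant, hence zero, and $\int_{|x|>1}q^2/|x|^2<\infty$. Theorem \ref{AND} now shows that $v_\infty$ is a combination of $\p_1U$ and $\p_2U$. Since $v_\infty(0)=0$, it vanishes. This contradiction proves the claim.

By \eqref{coer}, $\rho$ and $h$ are radial. Choose the gauge $A=\alpha(r)\nabla\theta$. The gradient of the phase of $u$ is $A-\rho^{-2}\nabla^\perp h$, which is a radial function times $\nabla\theta$. Being curl-free, it equals $\nabla\theta$. So $(u,A)$ is the radial vortex, and Theorem \ref{main} is proved. \qed

\section{Conclusion and perspectives}

For small $\e$, stability determines the profile of each vortex, and in the plane it leaves room for one vortex only. Two questions remain. The first is the conjecture of Jaffe and Taubes for $\e_0\le\e<\sqrt2$. Proposition \ref{relax} and Lemma \ref{abp} hold for every $\e$, but Proposition \ref{key} needs the magnetic field to be negligible at the scale of a core. The second is whether every stable solution of \eqref{GL0}, with no condition at infinity, is a plane wave or a vortex of degree $\pm1$. Our argument avoids this question by working only near contact points.

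\appendix
\section{Results used in the proofs}

\begin{theorem}[{\cite[Chapter III]{JT}}]\label{AJT}
For a smooth finite-energy solution of \eqref{GL} in $\R^2$, we have $|u|\le1$, and $1-|u|^2$, $|\nabla_Au|$ and $|h|$ decay exponentially at infinity.
\end{theorem}

Let $\mathcal L_uv=-\Delta v-(1-|u|^2)v+2\langle u,v\rangle u$. Recall that $U$ is a diffeomorphism from $\R^2$ onto the open unit disc.

\begin{theorem}[{\cite[Sections 3 and 4, Lemma 4.1]{LZ}}]\label{ALZ}
Let $u\not\equiv0$ solve \eqref{GL0} with $|u|<1$. Put $y=U^{-1}\circ u=re^{i\vartheta}$, $\xi_k=(\p_kU)\circ y$ and
\[
\mathcal D=10^{-3}(1+r^2)^{-3}\,|\D y\,\D y^T-\Id|^2 .
\]
There is a locally Lipschitz vector field $V$ such that, almost everywhere,
\begin{equation}\label{LZpt}
\sum_{k=1}^2\langle\xi_k,\mathcal L_u\xi_k\rangle+\mathcal D\le|\mathcal H|^2-\tfrac14(1-|u|^2)^4+\dive V .
\end{equation}
For $r\le1$ we have $|V|\le C|\D y|(1+|\D y|^2+|\D^2y|)$. For $r\ge1$,
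\begin{equation}\label{boundV}
|V|\le C\Big(\frac{|\nabla r|(1+r^2|\nabla\vartheta|^2)}{r^3}+\frac{|\nabla r|^3}{r^5}+\frac{|\nabla r||(\D^2y)_R|}{r^4}+\frac{|\nabla\vartheta||(\D^2y)_T|}{r}\Big),
\end{equation}
where the subscripts denote the components along $e^{i\vartheta}$ and $ie^{i\vartheta}$.
\end{theorem}

In \cite{LZ} this inequality is displayed after integration, for solutions with $|u|\to1$. Formulas (3.5), (4.5) and (4.6) there are obtained by pointwise algebra, by adding four explicit divergences, and by subtracting the integrand of (3.4), which is $|\mathcal H|^2-\frac14(1-|u|^2)^4$. The condition at infinity serves only to discard the integrals of these five terms. Keeping them, dropping the nonnegative term $\mathcal S$ and applying Lemma 4.1 of \cite{LZ} gives \eqref{LZpt}. In the notation of that paper, with $Z=9rH/(40+9r^2)$,
\begin{multline*}
V=\big(2rT^2+\tfrac12H'\big)\nabla r+\mathcal G_{\alpha\beta}\big(\D^2y^\beta\nabla y^\alpha-\Delta y^\beta\nabla y^\alpha\big)\\
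-\tfrac12\big[(Y+Z)|\nabla r|^2+(H'-Y-Z)r^2|\nabla\vartheta|^2\big]\nabla r+(\tau+Z)r^2(\nabla r\cdot\nabla\vartheta)\nabla\vartheta .
\end{multline*}
The coefficients depend only on $y$. By \cite[Section 4.1]{LZ}, $T=O(r^{-2})$, the functions $H'$, $Y$, $Z$ are $O(r^{-3})$, and $Y+Z$ and $\tau$ are $O(r^{-5})$. The radial and tangential eigenvalues of $\mathcal G$ are $O(r^{-4})$ and $O(r^{-2})$. This gives \eqref{boundV}.

\begin{theorem}[\cite{dPFK}]\label{AND}
If $\mathcal L_Uv=0$ and $\int|\nabla v|^2+(1-|U|^2)|v|^2+\langle U,v\rangle^2<\infty$, then $v$ is a real linear combination of $\p_1U$ and $\p_2U$.
\end{theorem}

\end{document}
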